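\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\sM}{\mathsf M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Jensen's formula for multi-frequency cocycles]{Multiplicative Jensen's formula and quantitative global theory of multi-frequency cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a multiplicative Jensen's formula for every analytic quasiperiodic
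cocycle, in any dimension and with any number of frequencies. The cocycle may be
singular, and no Diophantine condition is imposed. Zeros are replaced by the
growth rates of solutions of the untruncated Aubry dual equation, counted by von
Neumann dimension. With one frequency this is the ordinary dimension, and the
formula of Ge, Jitomirskaya, You and Zhou is the Schr\"odinger case. In the same
generality we show that the Lyapunov exponents depend continuously on the
cocycle, and that a gap between two exponents is dominated exactly when the
cocycle is regular. This characterizes the spectrum of multi-frequency
Schr\"odinger operators through dual Lyapunov exponents.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Multiplicative Jensen's formula}
For a $1$-periodic analytic function $f\not\equiv0$, Jensen's formula says that
$\e\mapsto\int_\T\ln|f(x+i\e)|dx$ is convex and piecewise affine, and that it
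turns at the heights of the zeros of $f$. Ge, Jitomirskaya, You and Zhou
\cite{GJYZ} found the counterpart of this for the complexified Lyapunov exponent
of a one-frequency Schr\"odinger operator with real potential $V$ and real
energy $E$:
\begin{equation}\label{old}
L_\e(E)=L_0(E)+\sum_j\big(2\pi|\e|-\hat L_j(E)\big)_+ .
\end{equation}
For a trigonometric polynomial $V$, the $\hat L_j$ are the nonnegative Lyapunov
exponents of the Aubry dual operator. For analytic $V$ they are defined as
limits along truncations. The question that opens \cite{GJYZ} is broader: it
asks for such a formula for an arbitrary analytic matrix. We answer it, for any
number of frequencies.

Throughout, $\alpha\in\T^d$, the numbers $1,\alpha_1,\dots,\alpha_d$ are
rationally independent, and $U\subset\R^d$ is an open convex neighborhood of
$0$. Let $V(z)=\sum_l\hat V_le^{2\pi il\cdot z}$ be holomorphic on $\T^d+iU$,
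and let $L_\e(E)$ be the Lyapunov exponent of
\[
A_E(\cdot+i\e),\qquad A_E(z)=\begin{pmatrix}E-V(z)&-1\\1&0\end{pmatrix},
\]
over $x\mapsto x+\alpha$. The dual eigenvalue equation is
\begin{equation}\label{dualS}
\sum_{l'\in\Z^d}\hat V_{l-l'}u(l')+2\cos2\pi(\theta+l\cdot\alpha)\,u(l)=Eu(l),
\qquad l\in\Z^d .
\end{equation}
If $d\ge2$, or if $V$ has infinitely many harmonics, there is no
finite-dimensional transfer matrix. We therefore count solutions directly.

Fix a direction $\xi\in\R^d\setminus\{0\}$ and put
$\cI=\{y\in\R:y\xi/2\pi\in U\}$. For $a<b$ in $\cI$ let
$\rho(x)=e^{2ax}+e^{2bx}$, and let $K_\theta(a,b)$ be the space of solutions
with
\[
\sum_{l\in\Z^d}\|u(l)\|^2/\rho(l\cdot\xi)<\infty .
\]
These are the solutions whose growth rate along $\xi$ lies between $a$ and $b$.
For $s\in\R$, let $\Pi_{\theta,s}$ be the orthogonal projection of $\ell^2$ onto
the closed subspace $\{\rho(l\cdot\xi+s)^{-1/2}u(l):u\in K_\theta(a,b)\}$, and
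set
\begin{equation}\label{dim}
\dim_\xi K(a,b)=\int_\R\int_\T\tr\Pi_{\theta,s}(0,0)\,d\theta\,ds .
\end{equation}
This is a von Neumann dimension. Translating the lattice shows that
\begin{equation}\label{cov}
\Pi_{\theta,s}(l+l_0,l'+l_0)=\Pi_{\theta+l_0\cdot\alpha,\,s+l_0\cdot\xi}(l,l').
\end{equation}
So for $\xi=e_1$, \eqref{dim} is the average of
$\sum_{l\in\Z e_1}\tr\Pi_{\theta,s}(l,l)$ over $\theta\in\T$ and $s\in[0,1]$,
that is, the number of solutions per site of the cross-section. For $d=1$ and
$\xi=1$ it equals $\int_\T\dim K_\theta(a,b)\,d\theta$.

\begin{Theorem}\label{thS}
For every analytic $V$, real or complex, and every $E\in\C$, there is a locally
finite positive measure $\hat\nu_\xi$ on $\cI$ such that
\begin{equation}\label{nu}
\hat\nu_\xi((a,b))=\dim_\xi K(a,b)\qquad\text{for all }a<b\text{ in }\cI .
\end{equation}
It is the second derivative of $y\mapsto L_{y\xi/2\pi}(E)$. In particular, if
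$V$ and $E$ are real and $\pm y\in\cI$, then
\begin{equation}\label{new}
L_{y\xi/2\pi}(E)=L_0(E)+\frac12\int\big(|y|-|\gamma|\big)_+\,d\hat\nu_\xi(\gamma).
\end{equation}
\end{Theorem}

We call $\hat\nu_\xi$ the {\bf dual Lyapunov distribution}.

Now let $A(z)=\sum_l\hat A_le^{2\pi il\cdot z}$ be any holomorphic map
$\T^d+iU\to M_m(\C)$. Its determinant may vanish, even identically. Let
$L_1(\e)\ge\dots\ge L_m(\e)\ge-\infty$ be the Lyapunov exponents of
$(\alpha,A(\cdot+i\e))$. For $t\in\R$ put
\[
L^k=L_1+\dots+L_k,\qquad
\Phi_t=\sum_{j=1}^m\max(L_j,t)=\max_{0\le k\le m}\big(L^k+(m-k)t\big).
\]
The functions $\Phi_t$ determine all the exponents, because
$L^k=\inf_t(\Phi_t-(m-k)t)$. The dual equation at level $t$ is
\begin{equation}\label{dualA}
(D_\theta u)(l):=e^{t+2\pi i(\theta+l\cdot\alpha)}u(l)
-\sum_{l'\in\Z^d}\hat A_{l-l'}u(l')=0,\qquad u(l)\in\C^m .
\end{equation}
It is the Fourier transform of $e^{t+2\pi i\theta}v(x+\alpha)=A(x)v(x)$. We
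define $K_\theta(a,b)$ and $\dim_\xi K(a,b)$ for it as above.

\begin{Theorem}[The multiplicative Jensen's formula]\label{thA}
For all $A$, $t$ and $\xi$, the function $N(y)=\Phi_t(y\xi/2\pi)$ is convex, and
the measure $\hat\nu_\xi=N''$ satisfies \eqref{nu}. Thus for $0<y\in\cI$,
\[
\sum_{j=1}^m\max\big(L_j(y\xi/2\pi),t\big)
=N(0)+N'(0+)\,y+\int_{(0,y)}(y-\gamma)\,d\hat\nu_\xi(\gamma).
\]
\end{Theorem}

With one frequency, the turning points are true growth rates of solutions of the
infinite-range equation.

\begin{Corollary}\label{cor1}
Let $d=1$ and $\xi=1$ in either theorem. Then $\hat\nu=\hat\nu_1$ is a locally
finite sum of atoms of integer mass. For a.e.\ $\theta$,
\[
\bigcup_{a<b}K_\theta(a,b)=\bigoplus_{\gamma\in\supp\hat\nu}E_\gamma(\theta),
\qquad\dim E_\gamma(\theta)=\hat\nu(\{\gamma\}),
\]
where every nonzero $u\in E_\gamma(\theta)$ satisfies
$\limsup_{l\to\pm\infty}|l|^{-1}\ln\|u(l)\|=\pm\gamma$.
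\end{Corollary}

\begin{Remark}
Piecewise affinity is due to Avila \cite{Av} and to Avila, Jitomirskaya and
Sadel \cite{AJS}. The proof of \eqref{old} in \cite{GJYZ} uses it, together with
continuity of the Lyapunov exponents. The proofs of Theorems \ref{thS} and
\ref{thA} use neither. Here a jump of the slope is an integer because it is a
dimension.
\end{Remark}

\begin{Remark}
For $d\ge2$ a measure is unavoidable. Take $m=1$,
$A=1+e^{2\pi iz_1}+e^{2\pi iz_2}$, $t=-1$ and $\xi=e_1$. Then
$N(y)=\int_\T\max(-y,\ln|1+e^{2\pi ix}|)\,dx$, so $\hat\nu_\xi$ is a probability
measure without atoms. In general, for $m=1$ the exponent $L_1$ is the Ronkin
function of $A$; see \cite{PR}.
\end{Remark}

The closest work on solution spaces of infinite-range equations concerns
operators on $\Z$. Ge and Jitomirskaya \cite{GJ} constructed an analytic center
cocycle for the dual of a one-frequency Schr\"odinger operator, as a limit of
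truncations. Li, Wang, You and Zhou \cite{LWYZ} constructed a center bundle
directly, for small potentials over general base dynamics. Their bundles are
defined at every phase, whereas Corollary \ref{cor1} is an almost everywhere
statement. On the other hand, it covers all turning points of all analytic
cocycles. Other interpretations of the one-frequency acceleration, through zeros
of determinants and through winding numbers, are in \cite{HaS,WWYZ}.

\subsection{Convergence of the dual Lyapunov exponents}
The main theorem of \cite{GJYZ} also asserts that the dual exponents converge
under truncation. This holds in full generality as well.

\begin{Theorem}\label{thC}
If $A^{(n)}\to A$ locally uniformly on $\T^d+iU$, then for all $k$ and $\e\in U$
the sums $L^k(\e)$ of $A^{(n)}$ converge in $[-\infty,\infty)$ to those of $A$.
Consequently, for all $t$ and $\xi$, the dual Lyapunov distributions of
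$A^{(n)}$ converge vaguely to that of $A$.
\end{Theorem}

If $d=1$ and $V$ is a trigonometric polynomial, the spaces $E_\gamma(\theta)$
are the Oseledets spaces of the finite-dimensional dual cocycle. So for real $V$
and $E$, Theorem \ref{thC} gives
$\hat\nu=\sum_j(\delta_{\hat L_j}+\delta_{-\hat L_j})$, and \eqref{new} becomes
\eqref{old}.

Continuity of the exponents was known for $d=1$ \cite{AJS} and for Diophantine
$\alpha$ \cite{DK}. For arbitrary $\alpha\in\T^d$ it was known for
Schr\"odinger cocycles \cite{Bou} and for $m=2$ with $\det A\not\equiv0$
\cite{Pow}. The papers \cite{AJS,Bou,Pow} also allow the frequency to vary; we
keep it fixed.

\subsection{Quantitative global theory}
A central theorem of the one-frequency theory says that regularity is equivalent
to domination \cite{Av,AJS}. Its proofs rely on features of one frequency. For
$d\ge2$, domination can fail on a whole homotopy class \cite{DK2}. The
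equivalence nevertheless survives; to our knowledge this is new for every
$d\ge2$.

\begin{Theorem}\label{thD}
Let $1\le k<m$ and $L_k(0)>t>L_{k+1}(0)$. The following are equivalent:
\begin{enumerate}
\item $(\alpha,A)$ is $k$-dominated;
\item $L^k(\e)$ is affine in a neighborhood of $\e=0$;
\item at level $t$, $0\notin\supp\hat\nu_{e_p}$ for $p=1,\dots,d$.
\end{enumerate}
\end{Theorem}

\subsection{A spectral application}
Let $V$ be real analytic, and let $\Sigma$ be the spectrum of
$(Hu)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n$. For $E\in\R$ define the smallest dual
exponent by
$\hat L_1(E)=\min_p\operatorname{dist}(0,\supp\hat\nu_{e_p})\in[0,\infty]$.
The classification of energies in \cite{GJYZ} extends to all $d$.

\begin{Corollary}\label{cor2}
For any number of frequencies,
\[
\Sigma=\{E\in\R:\ L_0(E)=0\ \text{ or }\ \hat L_1(E)=0\}.
\]
Moreover, $E$ is subcritical, meaning that $L_\e(E)=0$ for all small
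$\e\in\R^d$, if and only if $L_0(E)=0$ and $\hat L_1(E)>0$.
\end{Corollary}

Section \ref{s:app} describes the method, and Section \ref{s:pre} collects the
results we quote. Sections \ref{s:dim} and \ref{s:J} prove Jensen's formula.
Section \ref{s:scales} contains the multiscale estimates, from which Theorems
\ref{thC} and \ref{thD} are derived in Sections \ref{s:cont} and \ref{s:dom}.
The corollaries are proved in Section \ref{s:rem}.

\section{Our approach}\label{s:app}

There are three ingredients.
\begin{enumerate}
\item {\it A determinant that is invariant under duality} (Lemma \ref{l:det}).
The function $\Phi_t$ is the logarithm of a Fuglede--Kadison determinant.
Formulas of this kind are due to Deninger \cite{Den}. We derive ours from a
theorem of Haagerup and Schultz \cite{HS}; see also \cite{BHL}.

\item {\it An index formula without a Fredholm hypothesis} (Theorem
\ref{t:dim}). For $d\ge2$ the dual operator need not be invertible at any
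height, so contour integrals are unavailable. Instead we realize the solutions
as the cokernel of a multiplication operator on the Hardy space of a strip. The
model is the classical fact that the codimension of $\Theta H^2$ is the number
of zeros of a Blaschke product $\Theta$.

\item {\it Summable errors at every frequency} (Section \ref{s:scales}). We use
the avalanche principle of Goldstein and Schlag \cite{GS}. As in Bourgain's work
\cite{Bou}, we apply it in the presence of resonances. A doubling argument for
return times replaces the induction on resonances, and shows that the errors are
summable over all scales.
\end{enumerate}
For Theorem \ref{thD}, the third ingredient produces a Green's function on
almost every circle in the complex torus. The Green's functions on two parallel
circles differ by a solution of the dual equation. For a regular cocycle,
Jensen's formula says that no such solution exists. The Green's function is then
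holomorphic in each variable, and the maximum principle bounds it. Filling in
the region between good circles is an idea from \cite{AJS}.

\section{Preliminaries}\label{s:pre}

\subsection{Cocycles and dominated splitting}
Write $A_n(z)=A(z+(n-1)\alpha)\cdots A(z)$. Then
$L^k(\e)=\inf_n\frac1n\int\ln\|\Lambda^kA_n(x+i\e)\|dx$. This is upper
semicontinuous in $A$ and convex in $\e$. In particular, it is either finite and
continuous on $U$ or identically $-\infty$. By unique ergodicity \cite{Fur},
every continuous cocycle over $x\mapsto x+\alpha$ satisfies
\begin{equation}\label{furman}
\limsup_{n\to\infty}\frac1n\ln\sup_{x\in\T^d}\|A_n(x)\|\le L_1 .
\end{equation}

The cocycle is {\it $k$-dominated} if there is a continuous splitting
$\C^m=E^+(x)\oplus E^-(x)$, with $\dim E^+=k$ and
$A(x)E^\pm(x)\subset E^\pm(x+\alpha)$, such that for some $n$ we have
$\|A_n(x)v^+\|>\|A_n(x)v^-\|$ for all $x$ and all unit vectors
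$v^\pm\in E^\pm(x)$. As usual, $A$ is $k$-dominated if and only if $\Lambda^kA$
is $1$-dominated; see \cite{AJS}.

\subsection{Determinants}
Let $\cM$ be the algebra of bounded measurable families $B=(B_\theta)$ of
operators on $\ell^2(\Z^d,\C^m)$ that are covariant:
\[
B_\theta(l+l_0,l'+l_0)=B_{\theta+l_0\cdot\alpha}(l,l').
\]
It acts on $\mathfrak h=L^2(\T,\ell^2(\Z^d,\C^m))$. It is a factor of type
$\mathrm{II}_1$, with trace $\tau(B)=\int\tr B_\theta(0,0)d\theta$ and
$\tau(1)=m$. For a monotone function $f$, the map $B\mapsto\tau f(B)$ is
monotone on self-adjoint elements. For continuous $f$, it is strongly continuous
on bounded sets of self-adjoint elements.

The Fuglede--Kadison determinant $\Delta(B)=\exp\tau\ln|B|$ is multiplicative,
$\Delta(B^*)=\Delta(B)$, and $\Delta(B)>0$ implies $\ker B=0$ \cite{FK}. We use
three further results.

\smallskip
{\bf (A) Subharmonicity} \cite{Br}. If $F$ is holomorphic with values in $\cM$,
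then $\tau\ln(\delta+FF^*)$ is subharmonic for $\delta>0$. Indeed,
\[
\partial\bar\partial\,\tau\ln(\delta+FF^*)
=\delta\,\tau\big((\delta+FF^*)^{-1}F'(\delta+F^*F)^{-1}F'^*\big)\ge0 .
\]
Letting $\delta\downarrow0$, we see that $\ln\Delta(F)$ is subharmonic or
identically $-\infty$. If $F$ is invertible, the same applies to $F^{-1}$, so
$\ln\Delta(F)$ is harmonic.

\smallskip
{\bf (B) Factorization.} Let $W$ be a bounded continuous $\cM$-valued function
on the boundary of a strip, with $W\ge\eta>0$. Then there is a holomorphic
$\cM$-valued function $O$ in the strip, bounded and with bounded inverse, whose
strong boundary values satisfy $O^*O=W$ a.e. This is Arveson's theorem
\cite[Theorem 4.2.1]{Arv} for the algebra $H^\infty(\mathbb D)\bar\otimes\cM$,
moved to the strip by a conformal map.

\smallskip
{\bf (C) Brown measure.} For $T\in\cM$ there is a unique compactly supported
probability measure $\mu_T$ with $\ln\Delta(w-T)=m\int\ln|w-w'|\,d\mu_T(w')$ for
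all $w\in\C$ \cite{Br}. The distribution of $(T^{*n}T^n)^{1/2n}$ with respect to
$\tau/m$ converges weakly to the image of $\mu_T$ under $w\mapsto|w|$
\cite[Section 2]{HS}.

\subsection{Aubry duality}
On $L^2(\T^d\times\Z,\C^m)$, let $(S\psi)(x,n)=\psi(x,n+1)$, and let
$\mathbf A_\e$ be multiplication by $A(x+i\e+n\alpha)$. The map
\begin{equation}\label{aubry}
\psi\mapsto u_\theta(l)=\sum_n\int_{\T^d}\psi(x,n)
e^{-2\pi i(l\cdot x+n\theta+n\,l\cdot\alpha)}dx
\end{equation}
is unitary onto $\mathfrak h$. It turns $S$ into multiplication by
$e^{2\pi i(\theta+l\cdot\alpha)}$, and $\mathbf A_\e$ into convolution with
$\hat A_le^{-2\pi l\cdot\e}$. So it identifies $e^tS-\mathbf A_\e$ with the
element $D^\e\in\cM$ given by
\[
D^\e_\theta(l,l')=e^{2\pi(l'-l)\cdot\e}D_\theta(l,l').
\]

\begin{Lemma}\label{l:det}
For all $\e\in U$ we have $\ln\Delta(D^\e)=\Phi_t(\e)$.
\end{Lemma}

\begin{proof}
Let $T=S^{-1}\mathbf A_\e$, so that $\Delta(D^\e)=\Delta(e^t-T)$. The operator
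$T^{*N}T^N$ is multiplication by $(A_N^*A_N)(x+i\e+n\alpha)$. The trace $\tau$
is the sum of the vector states of $\delta_{n,0}v$, with $v$ in an orthonormal
basis of $\C^m$. By Kingman's theorem and (C), the radial distribution of
$\mu_T$ is $\frac1m\sum_j\delta_{\exp L_j(\e)}$.

Translation of $\theta$ is a trace-preserving automorphism of $\cM$ that
multiplies $T$ by an arbitrary unimodular constant. Hence $\mu_T$ is rotation
invariant. Finally, the mean of $\ln|e^t-w|$ over the circle $|w|=e^{L_j}$ is
$\max(L_j,t)$.
\end{proof}

\section{The dimension of the space of solutions}\label{s:dim}

Let $X$ be multiplication by $l\cdot\xi$. In this section $D$ is any element of
$\cM$ such that
\[
\sum_l\sup_\theta\|D_\theta(0,l)\|e^{y\,l\cdot\xi}<\infty\qquad(y\in\cI).
\]
Then $D(\zeta)=e^{-\zeta X}De^{\zeta X}$ is holomorphic for $\Re\zeta\in\cI$.
Conjugation by $e^{i\beta X}$, $\beta\in\R$, preserves $\cM$ and $\tau$. So
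$\ln\Delta(D(\zeta))$ depends only on $y=\Re\zeta$. Call it $N(y)$; it is convex
by (A).

\begin{Theorem}\label{t:dim}
If $N$ is finite on $\cI$, then for all $a<b$ in $\cI$ the solutions of
$D_\theta u=0$ satisfy
\[
\dim_\xi K(a,b)=N'(b-)-N'(a+).
\]
\end{Theorem}

\subsection{The Hardy space of the strip}
Fix $a<b$ and put $W_s=\rho(X+s)^{1/2}$. Since
$\rho(x+x')/\rho(x)\le\max(e^{2ax'},e^{2bx'})$, the operators $W_s^{-1}DW_s$ are
uniformly bounded. By definition, $\Pi_{\theta,s}$ projects onto the kernel of
$W_s^{-1}D_\theta W_s$. On $L^2(\R,\mathfrak h)$ define
\[
Z=\int^\oplus(W_s^{-1}DW_s)^*\,ds,\qquad
\Pi=\int^\oplus\Pi_{\cdot,s}\,ds .
\]
Then $1-\Pi$ is the projection onto the closure of the range of $Z$.

For $a<\Re\zeta<b$ let
\[
g_\zeta(x)=e^{\zeta x}\rho(x)^{-1/2},\qquad
\Gamma_\zeta\phi=\int_\R g_\zeta(X+s)\phi(s)\,ds\in\mathfrak h .
\]
With the same formula for $g_a$ and $g_b$, we have $g_a^2+g_b^2=1$, and
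$g_y^2\le1$ for $y\in[a,b]$. Apply the Paley--Wiener theorem at each site $l$,
in the variable $x=l\cdot\xi+s$. It shows that
$\phi\mapsto(\zeta\mapsto\Gamma_\zeta\phi)$ is unitary onto the
$\mathfrak h$-valued Hardy space $H^2$ of the strip, with norm
\[
\|f\|^2=\frac1{2\pi}\int_\R\big(\|f(a+i\beta)\|^2+\|f(b+i\beta)\|^2\big)d\beta .
\]
From the definitions,
\[
\Gamma_\zeta Z=F(\zeta)\Gamma_\zeta,\qquad
F(\zeta):=e^{\zeta X}D^*e^{-\zeta X}=D(\bar\zeta)^* .
\]
Thus $Z$ becomes multiplication by $F$, and $\ln\Delta(F(\zeta))=N(\Re\zeta)$.
Also $\Gamma_\zeta\Gamma_\zeta^*=c(y)$, where $c(y)=\int g_y^2\,dx$ satisfies
\begin{equation}\label{c}
2(y-a)c(y)\to1\quad(y\downarrow a),\qquad
2(b-y)c(y)\to1\quad(y\uparrow b).
\end{equation}

For $a<y<b$ put
\[
B(y)=\Gamma_y\Pi\Gamma_y^*=\int g_y(X+s)\,\Pi_{\cdot,s}\,g_y(X+s)\,ds,\qquad
R(y)=1-B(y)/c(y).
\]
By \eqref{cov} these belong to $\cM$, and $0\le R\le1$. If
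$p(s)=\int\tr\Pi_{\theta,s}(0,0)d\theta$, then
\begin{equation}\label{trB}
\tau B(y)=\int g_y^2\,p\,ds,\qquad\dim_\xi K(a,b)=\int p\,ds .
\end{equation}

\subsection{A Szeg\H{o} identity}
Let $\lambda$ be the affine function that agrees with $N$ at $a$ and $b$.

\begin{Lemma}\label{l:szego}
On $(a,b)$ we have $\frac12\tau\ln R=N-\lambda$. Moreover, for $0<\delta<1$ the
function $h_\delta=\frac12\tau\ln(\delta+(1-\delta)R)$ is convex.
\end{Lemma}

\begin{proof}
For $\eta>0$, use (B) to factor $F^*F+\eta=O_\eta^*O_\eta$ on the boundary, and
put $\Theta_\eta=FO_\eta^{-1}$. The function $\ln\Delta(O_\eta)$ is bounded, and
harmonic by (A). Its boundary value is $\frac12\tau\ln(F^*F+\eta)$, which is
constant on each boundary line. So it is an affine function $\lambda_\eta(y)$,
and $\lambda_\eta\downarrow\lambda$ as $\eta\downarrow0$. With
$R_\eta=\Theta_\eta\Theta_\eta^*$ we get
\begin{equation}\label{Reta}
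\tfrac12\tau\ln R_\eta(y)=N(y)-\lambda_\eta(y).
\end{equation}

Write $M_O$ for multiplication by $O$ on $H^2$. For $f\in H^2$ we have
$\|Ff\|^2+\eta\|f\|^2=\|O_\eta f\|^2$. Hence
$Z^*Z+\eta=M_{O_\eta}^*M_{O_\eta}$. Since $M_{O_\eta}$ is invertible,
\[
Y_\eta:=Z(Z^*Z+\eta)^{-1}Z^*=M_{\Theta_\eta}M_{\Theta_\eta}^*,\qquad
\Gamma_\zeta Y_\eta\Gamma_\zeta^*=c(y)R_\eta(\zeta).
\]
This has two consequences.

First, $Y_\eta$ acts separately for each $s$, and
$g_{y+i\beta}(X+s)=e^{i\beta s}e^{i\beta X}g_y(X+s)$. Therefore
$R_\eta(y+i\beta)=e^{i\beta X}R_\eta(y)e^{-i\beta X}$. The subharmonic function
$\tau\ln(\delta+(1-\delta)R_\eta(\zeta))$ thus depends only on $y$, and is
convex.

Second, $Y_\eta$ increases strongly to $1-\Pi$ as $\eta\downarrow0$. So
$R_\eta(y)$ increases strongly to $R(y)$. In particular $h_\delta$ is a limit of
convex functions.

It remains to pass to the limit in \eqref{Reta}. Clearly
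$\tau\ln R\ge\tau\ln R_\eta$. The function $x\mapsto\ln(x+\delta)-\ln x$ is
decreasing, so for $\eta\le1$,
\[
\tau\ln(R_\eta+\delta)-\tau\ln R_\eta\le\tau\ln(R_1+\delta)-\tau\ln R_1 .
\]
The right side tends to $0$ with $\delta$, because $\tau\ln R_1$ is finite. Let
$\eta\downarrow0$ and then $\delta\downarrow0$. This gives
$\tau\ln R\le\lim_\eta\tau\ln R_\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{t:dim}}
Put $p_a=\int g_a^2p$ and $p_b=\int g_b^2p$, so that
$\dim_\xi K(a,b)=p_a+p_b$. We show that
\[
p_a=\lambda'-N'(a+),\qquad p_b=N'(b-)-\lambda' .
\]

{\bf Upper bound.} Since $1-x\le-\ln x$, Lemma \ref{l:szego} gives
\[
\int g_y^2\,p=c(y)\,\tau(1-R(y))\le2c(y)\big(\lambda(y)-N(y)\big).
\]
By \eqref{c} and Fatou's lemma, $p_a\le\lambda'-N'(a+)$ and
$p_b\le N'(b-)-\lambda'$. In particular $p\in L^1(\R)$, and
$\tau B(y)\to p_a$ as $y\downarrow a$.

{\bf Lower bound.} We first claim that
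\begin{equation}\label{ui}
\tau(B(y)^2)/c(y)\to0\qquad(y\downarrow a).
\end{equation}
Fix $s_0>0$. Define $B_1,B_2\in\cM$ like $B$, with $g_y$ replaced by
$g_y1_{\{|x|\le s_0\}}$ and $g_y1_{\{|x|>s_0\}}$. Then
\[
B\le2B_1+2B_2,\qquad\|B_1\|\le2s_0,\qquad\tau B_2\le\int_{|s|>s_0}p .
\]
Since $\|B\|\le c(y)$,
\[
\tau(B^2)\le2\tau(BB_1)+2\tau(BB_2)\le4s_0\int p+2c(y)\int_{|s|>s_0}p .
\]
Divide by $c(y)$, let $y\downarrow a$, and then let $s_0\to\infty$. This proves
\eqref{ui}.

For $0\le x\le1$ we have $-\ln(1-(1-\delta)x)\le x+C_\delta x^2$. Hence
\[
0\le-2h_\delta(y)\le\frac{\tau B(y)}{c(y)}+C_\delta\frac{\tau(B(y)^2)}{c(y)^2}.
\]
By \eqref{c} and \eqref{ui}, $h_\delta(a+)=0$ and
$\liminf_{y\downarrow a}h_\delta(y)/(y-a)\ge-p_a$. Convexity now gives
\[
h_\delta(y)\ge-p_a(y-a)\qquad\text{for all }y\in(a,b).
\]
This bound does not depend on $\delta$. Letting $\delta\downarrow0$, we obtain
$N(y)-\lambda(y)\ge-p_a(y-a)$, and so $p_a\ge\lambda'-N'(a+)$. The argument at
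$b$ is the same. \qed

\section{Jensen's formula: Proof of Theorems \ref{thS} and \ref{thA}}\label{s:J}

For the operator \eqref{dualA} we have $D(y)=D^{y\xi/2\pi}$. By Lemma
\ref{l:det}, $\ln\Delta(D(y))=\Phi_t(y\xi/2\pi)\ge mt$. So Theorem \ref{t:dim}
applies, and gives Theorem \ref{thA}.

For Theorem \ref{thS}, take $A=A_E$ and $t=0$, so that $\Phi_0(\e)=L_\e(E)$. The
solutions of \eqref{dualA} are exactly the sequences
\[
2^{-1/2}\big(u(l),\,e^{-2\pi i(\theta+l\cdot\alpha)}u(l)\big)
\]
with $u$ a solution of \eqref{dualS}. This correspondence is an isometry at each
site, so it preserves \eqref{dim}. Finally, every convex function satisfies
\[
N(y)+N(-y)-2N(0)=\int(|y|-|\gamma|)_+\,N''(d\gamma).
\]
If $V$ and $E$ are real, then $N$ is even, and this is \eqref{new}. \qed

\section{Growth of the cocycle at all scales}\label{s:scales}

In this section $L_1(0)>L_2(0)$, with $L_2=-\infty$ if $m=1$. After multiplying
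$A$ by a constant we may assume that
\[
L:=L_1(0)>0,\qquad L_1(0)+L_2(0)\le0 .
\]
Fix $0<\eta\le L/100$, and let $\cC_r=\T+i(-r,r)$. By \eqref{furman} there is
$n_0$ with $\|A_{n_0}\|<e^{(L+\eta)n_0}$ and
$\|\Lambda^2A_{n_0}\|<e^{\eta n_0}$ on $\T^d$. These are open conditions. So for
small $r$, on the closure of $\cC_{4r}^d$ and for all $n\ge0$,
\begin{equation}\label{upper}
\|A_n(z)\|\le Ce^{(L+\eta)n},\qquad
\|\Lambda^2A_n(z)\|\le Ce^{\eta n},\qquad
|L_1(\Im z)-L|\le\eta .
\end{equation}
We regard $L_1$ as a function of $z$, write $\|\cdot\|_1$ for the norm of
$L^1(\cC_{3r}^d)$, and put
\[
f_n=\frac1n\ln^+\|A_n\| .
\]
The functions $f_n$ and $L_1$ are continuous and plurisubharmonic on
$\cC_{4r}^d$, with values in a fixed interval $[0,C_0]$. We take
$C_0\ge\ln\sup\|A\|$. By Kingman's theorem, $\|f_n-L_1\|_1\to0$.

The lemmas of this section use only \eqref{upper} and these bounds. They
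therefore hold, with uniform constants, when $f_n$ is formed from any cocycle
close to $A$ on $\cC_{4r}^d$, while $L$ and $L_1$ still refer to $A$.

\subsection{Return times}
Let $\|\cdot\|_{\T^d}$ be the distance to $0$ in the maximum norm, and put
\[
\kappa_j=2^{-j}+\max_{2^j\le n<2^{j+1}}\ \min_{p\in\Z}
\Big(\frac{|p|}{n}+\|(n-p)\alpha\|_{\T^d}\Big).
\]

\begin{Lemma}\label{l:return}
For every $\vartheta>0$ we have $\sum_j\kappa_j^\vartheta<\infty$.
\end{Lemma}

\begin{proof}
The maximum is at most $1/2$. It suffices to show that, for $0<\beta<1/2$, it
exceeds $\beta$ for at most $C\ln^2(1/\beta)$ values of $j$. Let
\[
Q(n)=\{q\alpha+h:\ q\in\Z,\ |q|\le n,\ |h|_\infty\le\beta/4\}\subset\T^d .
\]
Its measure is nondecreasing in $n$ and lies in $[(\beta/2)^d,1]$.

Suppose that the minimum exceeds $\beta$ for some $n\in[2^j,2^{j+1})$. Then
$Q(\beta n/4)$ is disjoint from its translate by $n\alpha$, and both sets lie in
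$Q(2n)$. So $|Q|$ at least doubles across the interval
$[\beta2^{j-2},2^{j+2}]$. At most $d\log_2(2/\beta)$ such intervals can be
pairwise disjoint, and each meets at most $C\ln(1/\beta)$ others.
\end{proof}

\subsection{Estimates on circles}
For $\phi\ge0$ and $z_p=x_p+i\e_p$, define
\[
\sM_p\phi=\int_{-2r}^{2r}\sup_{x_p\in\T}\phi\ d\e_p .
\]
This is a function of the remaining variables. The operator $\sM_p$ is monotone
and countably subadditive.

\begin{Lemma}\label{l:circle}
Let $g$ be a difference of two continuous plurisubharmonic functions
$\cC_{4r}^d\to[0,C_0]$. Then $\|g(\cdot+h)-g\|_1\le C|h|$ for $h\in\R^d$. For
each $p$ and all values of the other variables,
\begin{equation}\label{M1}
\sM_p|g|\le C\Big(\int_{\cC_{3r}}|g|\,dx_p\,d\e_p\Big)^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{Md}
\sM_d\cdots\sM_1|g|\le C\|g\|_1^{2^{-d}} .
\end{equation}
\end{Lemma}

\begin{proof}
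Fix all variables except one. The Laplacian $\mu$ of $g$ has total variation at
most $C$ on $\cC_{7r/2}$. Let $\chi_\delta$ be a radial mollifier at scale
$\delta<r/2$. Then $g=g*\chi_\delta+k_\delta*\mu$, where $k_\delta$ is the
logarithmic kernel minus its mollification. The function $k_\delta$ is supported
in the disc of radius $\delta$, and $\|\nabla k_\delta\|_{L^1}\le C\delta$.
Hence for $r'\le3r$,
\[
\|\nabla g\|_{L^1(\cC_{r'})}\le C\delta^{-1}\|g\|_{L^1(\cC_{r'+\delta})}+C\delta .
\]
Taking $r'=3r$ and $\delta=r/4$ gives the first claim. For \eqref{M1}, take
$r'=2r$, let $\delta$ be a small multiple of $\|g\|_{L^1(\cC_{3r})}^{1/2}$, and
use $\sup_x|g|\le\int(|g|+|\partial_xg|)dx$.

For \eqref{Md}, we show by induction that
$\sM_p\cdots\sM_1|g|\le C(\int_{\cC_{3r}^p}|g|)^{2^{-p}}$, where the integral is
in the first $p$ variables. Applying $\sM_{p+1}$ to the right side and using
H\"older's inequality gives at most
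$C(\int_{\cC_{3r}^p}\sM_{p+1}|g|)^{2^{-p}}$. By \eqref{M1} and H\"older's
inequality again, this is at most
$C(\int_{\cC_{3r}^{p+1}}|g|)^{2^{-p-1}}$.
\end{proof}

\subsection{The choice of scales}
For a singular cocycle, $f_n$ need not be almost invariant under translation by
$\alpha$ with uniform constants. We get around this by averaging over the
scales. For $\sigma\in[1,2)$ let $n_j=\lfloor2^j\sigma\rfloor$, and define
\[
\omega_j(z)=\sum_{s=0}^2\sum_{q=-3}^3
\big|f_{2^sn_j}(z+qn_j\alpha)-f_{n_{j+s}}(z)\big| .
\]

\begin{Lemma}\label{l:scales}
We have $\int_1^2\|\omega_j\|_1\,d\sigma\le C\kappa_j$.
\end{Lemma}

\begin{proof}
Let $\varphi(n)=\int_{\cC_{3r}^d}n(C_0-f_n)$, so that $0\le\varphi(n)\le Cn$. If
$[p,p+n)\subset[0,n')$, then
\[
nf_n(z+p\alpha)+C_0(n'-n)-n'f_{n'}(z)\ge0,
\]
and the integral of the left side is $\varphi(n')-\varphi(n)$. Thus $\varphi$ is
nondecreasing, and
\begin{equation}\label{nest}
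\|nf_n(\cdot+p\alpha)-n'f_{n'}\|_1\le C(n'-n)+\varphi(n')-\varphi(n).
\end{equation}

Write $n_j\alpha=p\alpha+h$ in $\T^d$, with $|p|\le\kappa_jn_j$ and
$|h|_\infty\le\kappa_j$. By Lemma \ref{l:circle}, replacing $qn_j\alpha$ by
$qp\alpha$ in $\omega_j$ costs at most $C\kappa_j$ in norm. Since
$0\le n_{j+s}-2^sn_j\le3$, the intervals $[qp,qp+2^sn_j)$ and $[0,n_{j+s})$ lie
in a common interval of length $2^sn_j+P$, where
$P=\lceil9\cdot2^j\kappa_j\rceil$. Applying \eqref{nest} to each of them gives
\[
\|\omega_j\|_1\le C\kappa_j
+C2^{-j}\sum_{s=0}^2\big(\varphi(2^sn_j+P)-\varphi(2^sn_j)\big).
\]
As $\sigma$ varies, $n_j$ is uniformly distributed on the integers of
$[2^j,2^{j+1})$. So the mean of each term of the sum is at most
\[
2^{-j}\sum_{n\le2^{j+3}}\big(\varphi(n+P)-\varphi(n)\big)
\le2^{-j}P\,\varphi(2^{j+3}+P)\le CP .\qedhere
\]
\end{proof}

\subsection{The avalanche principle}
The total error from scale $J$ on is
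\[
\cE_J=|f_{n_J}-L_1|+|f_{n_{J+1}}-L_1|+\sum_{j\ge J}\omega_j .
\]

\begin{Lemma}\label{l:ap}
There are $c_0>0$ and $J_0$, independent of $\sigma$, with the following
property. If $J\ge J_0$, $z\in\cC_{3r}^d$ and $\cE_J(z)\le c_0$, then
\[
\|A_{2n_j}(z+qn_j\alpha)\|\ge e^{2n_j(L-2\eta)}\qquad(j\ge J,\ |q|\le3).
\]
\end{Lemma}

\begin{proof}
Let $w_j=f_{n_j}(z)-L_1(\Im z)$, and take $c_0\le\eta/2$. It suffices to prove
that $|w_j|\le\eta/2$ for all $j\ge J$. This holds for $J$ and $J+1$. Assume
that it holds up to $j+1$.

Put $n=n_j$ and $B_q=A_n(z+qn\alpha)$ for $0\le q\le3$. The numbers
$\frac1n\ln\|B_q\|$ and $\frac1{2n}\ln\|B_{q+1}B_q\|$ lie within $2\eta$ of $L$.
Hence
\[
\beta_q:=\frac{\|B_{q+1}B_q\|}{\|B_{q+1}\|\,\|B_q\|}\ge e^{-8\eta n},\qquad
\frac{\|\Lambda^2B_q\|}{\|B_q\|^2}\le\delta:=Ce^{-(2L-5\eta)n}.
\]
The second bound says that $B_q/\|B_q\|=u_qv_q^*+O(\delta)$ for some unit
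vectors $u_q,v_q$. So $\beta_q=|v_{q+1}^*u_q|+O(\delta)$, and
\[
\frac{\|B_3B_2B_1B_0\|}{\prod_q\|B_q\|}=\beta_0\beta_1\beta_2+O(\delta)
=\beta_0\beta_1\beta_2\big(1+O(e^{-Ln})\big).
\]
Taking logarithms,
\[
\ln\|A_{4n}(z)\|=\sum_{q=0}^2\ln\|B_{q+1}B_q\|-\ln\|B_1\|-\ln\|B_2\|+O(e^{-Ln}).
\]
The right side is positive, so the left side equals $4nf_{4n}(z)$. By the
definition of $\omega_j$,
\[
4w_{j+2}=6w_{j+1}-2w_j+O\big(\omega_j(z)+e^{-Ln_j}\big).
\]
In terms of $y_j=2w_{j+1}-w_j$, this reads
$y_{j+1}-y_j=O(\omega_j(z)+e^{-Ln_j})$. Summing from $J$, we get
\[
|y_{j+1}|\le C\big(\cE_J(z)+e^{-L2^J}\big)\le\eta/2
\]
for suitable $c_0$ and $J_0$. Since $w_{j+2}=(w_{j+1}+y_{j+1})/2$, the induction
is complete.
\end{proof}

\section{Continuity: Proof of Theorem \ref{thC}}\label{s:cont}

After a translation we may take $\e=0$. By upper semicontinuity, we need only
prove that $L^k$ is lower semicontinuous at $A$ when it is finite there. For
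every cocycle the sequence $k\mapsto L^k$ is concave. For $A$ it is affine
between consecutive indices of
\[
\{0\}\cup\{k:L_k>L_{k+1}\},\qquad L_{m+1}:=-\infty .
\]
So it suffices to treat these indices. Passing to $\Lambda^kA$ and normalizing,
we are in the setting of Section \ref{s:scales}, with $\eta$ as small as we
like.

Choose $\beta>0$ with $5\beta<c_0|\cC_r^d|$. By Lemma \ref{l:return}, we can
choose $J\ge J_0$ such that $\|f_n-L_1\|_1\le\beta$ for all $n\ge2^J$, and such
that $C\sum_{j\ge J}\kappa_j\le\beta$, where $C$ is the constant of Lemma
\ref{l:scales}.

Let $A'$ be close to $A$, and form $f_n$, $\omega_j$ and $\cE_J$ from $A'$. Then
$\|f_n-L_1\|_1\le2\beta$ for the finitely many $n\in[2^J,2^{J+2})$. By Lemma
\ref{l:scales}, some $\sigma$ gives $\sum_{j\ge J}\|\omega_j\|_1\le\beta$. For
this $\sigma$ we have $\|\cE_J\|_1\le5\beta$. So $\cE_J\le c_0$ on a subset of
$\cC_r^d$ of positive measure.

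Let $L_1'$ be the top exponent of $A'$. By Lemma \ref{l:ap} and Kingman's
theorem, $L_1'(\e)\ge L-2\eta$ for some $\e\in(-r,r)^d$. By \eqref{upper},
$L_1'(2\e)\le L+\eta$. Convexity gives
\[
L_1'(0)\ge2L_1'(\e)-L_1'(2\e)\ge L-5\eta .
\]
This proves the continuity of every $L^k$, and hence of $\Phi_t$. Pointwise
convergence of convex functions implies vague convergence of their second
derivatives, so the last assertion follows from Theorem \ref{thA}. \qed

\section{Regularity and domination: Proof of Theorem \ref{thD}}\label{s:dom}

By continuity in $\e$, $\Phi_t=L^k+(m-k)t$ near $0$. By Theorem \ref{thA},
condition (3) says that $L^k$ is affine near $0$ on each coordinate axis. In
that case, subtract the affine function that agrees with it on these segments.
The remainder is convex, is nonpositive on their convex hull, and vanishes at
the interior point $0$. So it vanishes near $0$. Thus (2) and (3) are
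equivalent.

Assume (1). Apply \eqref{furman} to $A|_{E^-}$ and to the inverse of $A|_{E^+}$.
It shows that $e^{-t}A$ contracts $E^-$ and expands $E^+$ uniformly
exponentially. Hence $e^tS-\mathbf A_0$ is invertible, and so is $D(\zeta)$ for
small $\zeta$, for any $\xi$. By (A), $N$ is affine near $0$, which gives (3).

It remains to show that (2) implies (1). Passing to $\Lambda^kA$ and
normalizing, we may assume that $k=1$ and that we are in the setting of Section
\ref{s:scales}. We take $\eta=L/100$, and choose $r$ so small that $L_1$ is
affine on $(-4r,4r)^d$. By \eqref{upper}, $L_1>0>L_2$ there, so $\Phi_0=L_1$.
From now on $t=0$.

By Lemmas \ref{l:return} and \ref{l:scales} and H\"older's inequality, we can
fix $\sigma$ with $\sum_j\|\omega_j\|_1^{2^{-d}}<\infty$. Applying Lemma
\ref{l:circle} to each term of $\cE_J$, we find that as $J\to\infty$,
\begin{equation}\label{small}
\int_{\cC_{2r}^{d-1}}\sM_p\cE_J\to0\quad(1\le p\le d),\qquad
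\sM_d\cdots\sM_1\cE_J\to0 .
\end{equation}

\subsection{The Green's function}

\begin{Lemma}\label{l:green}
Let $J\ge J_0$, $z\in\cC_{3r}^d$ and $\cE_J(z)\le c_0$. Then the equation
\begin{equation}\label{green}
G_{n+1}-A(z+n\alpha)G_n=\delta_{n,-1}\,\mathrm{Id},\qquad n\in\Z,
\end{equation}
has a unique bounded solution $G_n(z)\in M_m(\C)$. It satisfies
$\|G_n(z)\|\le C_Je^{-L|n|/2}$, where $C_J$ does not depend on $z$.
\end{Lemma}

\begin{proof}
Write $A_{[p,n)}=A_{n-p}(z+p\alpha)$. Let $N=n_j$ with $j\ge J$. By Lemma
\ref{l:ap}, $w:=\|A_{[-N,N)}\|\ge e^{2N(L-2\eta)}$. Choose unit vectors $u,v$
with $u^*A_{[-N,N)}v=w$. For $|n|\le N$ put
\[
\phi_n=A_{[-N,n)}v,\qquad\psi_n=A_{[n,N)}^*u,\qquad
Q_n=\mathrm{Id}-\phi_n\psi_n^*/w .
\]
Since $\psi_n^*\phi_n=w$, we have
$\|Q_nv'\|\le\|\psi_n\|\,\|v'\wedge\phi_n\|/w$ for every vector $v'$. Using
\eqref{upper}, we obtain for $-N\le p\le n\le N$
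\begin{align}
\|Q_nA_{[p,n)}\|&\le\|\psi_n\|\,\|\Lambda^2A_{[p,n)}\|\,\|\phi_p\|/w
\le Ce^{-L(n-p)+6\eta N},\label{g1}\\
\|\phi_p\psi_n^*\|/w&\le Ce^{-L(n-p)+6\eta N}.\label{g2}
\end{align}

Define $G_n^N=Q_nA_{[0,n)}$ for $0\le n\le N$, and $G_n^N=-\phi_n\psi_0^*/w$ for
$-N\le n<0$. Because $\psi_n^*A_{[0,n)}=\psi_0^*$, this solves \eqref{green} for
$-N\le n<N$. By \eqref{g1} and \eqref{g2},
$\|G_n^N\|\le Ce^{-L|n|+6\eta N}$.

Every solution $Y$ of the homogeneous equation on $[-N,N]$ satisfies
$Y_n=Q_nA_{[-N,n)}Y_{-N}+\phi_n\psi_N^*Y_N/w$. Hence
\begin{equation}\label{poisson}
\|Y_n\|\le Ce^{-L(N-|n|)+6\eta N}\big(\|Y_{-N}\|+\|Y_N\|\big).
\end{equation}
Letting $j\to\infty$ proves uniqueness.

For existence, let $N'=n_{j+1}\le3N$ and apply \eqref{poisson} to
$G^{N'}-G^N$. This gives
\[
\|G_n^{N'}-G_n^N\|\le Ce^{-(L-24\eta)N}\qquad(|n|\le N).
\]
So $G_n^{n_j}$ converges to a solution $G_n$. To get the stated bound, compare
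$G_n$ with $G_n^N$ for the least $N=n_j\ge|n|$ with $j\ge J$.
\end{proof}

By uniqueness, $G_n$ is continuous on each of the relatively closed sets
$\{\cE_J\le c_0\}$. By \eqref{small}, it is defined a.e.\ on $\cC_{2r}^d$.

\subsection{Holomorphy in each variable}
This is the only step that uses regularity.

\begin{Lemma}\label{l:hol}
For each $p$ and almost all values in $\cC_{2r}$ of the other variables, every
$G_n$ agrees a.e.\ with a holomorphic function of $z_p\in\cC_{2r}$.
\end{Lemma}

\begin{proof}
Take $p=1$ and write $z'=x'+i\e'$ for the other variables. By \eqref{small} and
Fatou's lemma, for a.e.\ $(\e_1,z')$ there is $J\ge J_0$ with
$\sup_{x_1}\cE_J\le c_0$. Then $G$ is bounded in $\ell^2$ along the whole
circle. Fix $\e'$ and heights $a<b$ such that this holds at $\e_1=a$ and at
$\e_1=b$ for a.e.\ $x'$. Almost every triple $(\e',a,b)$ with $a<b$ has this
property.

Let $\Omega$ be the set of $x'$ for which both bounds are at most a given
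number. For $v\in\C^m$ and $y\in\{a,b\}$, put
\[
\psi^y(x,n)=1_\Omega(x')\,G_n(x_1+iy,z')\,v\ \in L^2(\T^d\times\Z,\C^m).
\]
Then $(S-\mathbf A_{(y,\e')})\psi^y=1_\Omega(x')\delta_{n,-1}v$. The right side
depends neither on $y$ nor on $x_1$. So its image $h$ under \eqref{aubry} is
supported on $l_1=0$.

Let $u^y$ be the image of $\psi^y$, and let $D$ be the dual operator of
$A(\cdot+i(0,\e'))$. We get
\[
D\big(e^{2\pi yl_1}u^y\big)=e^{2\pi yl_1}h=h\qquad(y=a,b).
\]
Therefore, for a.e.\ $\theta$ and with $\xi=e_1$,
\[
e^{2\pi al_1}u_\theta^a-e^{2\pi bl_1}u_\theta^b\in K_\theta(2\pi a,2\pi b).
\]
Since $\Phi_0$ is affine, Theorem \ref{thA} gives
$\dim_{e_1}K(2\pi a,2\pi b)=0$. By \eqref{cov}, $K_\theta(2\pi a,2\pi b)=0$ for
a.e.\ $\theta$, so the difference vanishes.

Now let $\Omega$ increase to a set of full measure, and apply Fubini's theorem.
For a.e.\ $z'$, the coefficients
\[
e^{2\pi yl_1}\int_\T G_n(x_1+iy,z')e^{-2\pi il_1x_1}dx_1,\qquad l_1\in\Z,
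\]
are the same for almost all $y\in(-2r,2r)$. The Fourier series with these
coefficients converges on $\cC_{2r}$ and is the required function.
\end{proof}

\subsection{The maximum principle}
By \eqref{small}, we can fix $J\ge J_0$ with
$\sM_d\cdots\sM_1\cE_J\le c_0(r/2)^d$. Put $\Xi_0=\cE_J$ and
$\Xi_p=\sM_p\Xi_{p-1}$, a function of $z_{p+1},\dots,z_d$. We claim that for
$0\le p\le d$ and a.e.\ $z\in\cC_r^p\times\cC_{2r}^{d-p}$,
\begin{equation}\label{claim}
\Xi_p\le c_0(r/2)^p\quad\Longrightarrow\quad
\|G_n(z)\|\le C_Je^{-L|n|/2}\ \text{ for all }n .
\end{equation}

For $p=0$ this is Lemma \ref{l:green}. Assume it for $p-1$, and fix generic
values of all variables except $z_p$, with $\Xi_p\le c_0(r/2)^p$. By Chebyshev's
inequality, the heights $\e_p$ at which
$\sup_{x_p}\Xi_{p-1}>c_0(r/2)^{p-1}$ have measure at most $r/2$. So the
remaining heights have positive measure in both $(-2r,-r)$ and $(r,2r)$. Choose
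a generic one in each interval. By the induction hypothesis, the holomorphic
functions of Lemma \ref{l:hol} obey the bound in \eqref{claim} on these two
circles. By the maximum principle they obey it on $\cC_r$. This proves the
claim.

For $p=d$ we get $\|G_n(z)\|\le C_Je^{-L|n|/2}$ a.e.\ on $\cC_r^d$. For a.e.\
$\e\in(-r,r)^d$, the kernel $G_{n-n'-1}(x+i\e+(n'+1)\alpha)$ is then a right
inverse of $S-\mathbf A_\e$, with norm bounded independently of $\e$. The
operator $S-\mathbf A_\e$ is injective by Lemma \ref{l:det}, so it is
invertible. Letting $\e\to0$, we find that $S-\mathbf A_0$ is invertible.

We finish with Mather's argument \cite{Ma}. Let $T=S^{-1}\mathbf A_0$.
Conjugation by the multipliers $e^{2\pi in\phi}$, $\phi\in\T$, rotates $T$. So
the spectrum of $T$ is rotation invariant, and it misses the unit circle. Let
$P$ be the Riesz projection for the unit disc. It commutes with these
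multipliers, and it lies in the $C^*$-algebra generated by $S$ and the
multiplications by $B(x+n\alpha)$, $B\in C(\T^d,M_m(\C))$. Averaging over $\phi$
shows that $P$ is itself such a multiplication, by a continuous projection
$P(x)$.

Since $P$ commutes with $T$, the bundles $\operatorname{ran}P(x)$ and
$\ker P(x)$ are invariant. The first is uniformly contracted and the second is
uniformly expanded. Since $L_1>0>L_2$, the second has dimension one. Thus the
cocycle is $1$-dominated. \qed

\section{Proofs of the remaining results}\label{s:rem}

\noindent{\bf Proof of Corollary \ref{cor1}.}
By Section \ref{s:J} it suffices to treat \eqref{dualA}. The function
$\dim K_\theta(a,b)$ is measurable and invariant under
$\theta\mapsto\theta+\alpha$. So it equals its mean $\hat\nu((a,b))$ a.e. Hence
$\hat\nu$ gives integer mass to every such interval, and it is a locally finite
sum of atoms of integer mass.

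Discard a null set of $\theta$, so that $\dim K_\theta(a,b)=\hat\nu((a,b))$ for
all rational $a<b$ in $\cI$. Since $\Delta(D(y))>0$, we may also assume that
\begin{equation}\label{inj}
D_\theta u=0,\quad e^{-yl}u\in\ell^2\ \text{ for some rational }y\in\cI
\quad\Longrightarrow\quad u=0 .
\end{equation}

For an atom $\gamma$, let $E_\gamma(\theta)=K_\theta(a,b)$, where $(a,b)$ is a
rational interval that contains $\gamma$ and no other atom. The spaces
$K_\theta$ increase with the interval and these ones have equal dimension, so
the choice does not matter. If $u\in K_\theta(a,b)\cap K_\theta(a',b')$ with
$b\le a'$, then $e^{-bl}u\in\ell^2$. By \eqref{inj}, the sum of the
$E_\gamma(\theta)$ is direct. Counting dimensions shows that it contains every
$K_\theta(a,b)$.

Finally, each $u\in E_\gamma(\theta)$ satisfies
$\|u(l)\|\le C_\delta e^{\gamma l+\delta|l|}$ for all $\delta>0$. If either
upper limit in the statement were smaller than claimed, then $e^{-yl}u\in\ell^2$
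for some rational $y$ near $\gamma$. By \eqref{inj}, $u$ would vanish. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor2}.}
By Johnson's theorem \cite{Jo}, $E\notin\Sigma$ if and only if $(\alpha,A_E)$ is
uniformly hyperbolic, that is, $1$-dominated. By Theorem \ref{thD} with $t=0$,
this holds if and only if $L_0(E)>0$ and $\hat L_1(E)>0$.

By \eqref{new}, $\hat L_1(E)>0$ if and only if $L_\e(E)$ is constant near $0$ on
each coordinate axis. By convexity, this holds if and only if it is constant
near $0$. The second assertion follows. \qed

\end{document}
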